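\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bA}{\mathbb A}
\newcommand{\bL}{\mathbb L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\bsm}{\left(\begin{smallmatrix}}
\newcommand{\esm}{\end{smallmatrix}\right)}
\DeclareMathOperator{\Sf}{Sf}
\DeclareMathOperator{\St}{St}
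\DeclareMathOperator{\ks}{ks}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Diffeo}{Diffeo}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title[Mapping class groups of non-simply connected 4-manifolds]{Pseudo-isotopy and stable mapping class groups of non-simply connected 4-manifolds with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Orson and Powell classified the automorphisms of compact simply connected 4-manifolds up to pseudo-isotopy and up to smooth stable isotopy. We extend both results to every fundamental group, by exact sequences that involve bordism groups and a Witt group of Seifert forms. For free groups, and more generally for 2-dimensional groups satisfying the Farrell--Jones conjecture, we obtain an algebraic formula with no hypothesis on the boundary.
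\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact, connected, oriented 4-manifold, whose boundary may be empty or disconnected. Write $\pi=\pi_1(X)$, $\Lambda=\Z[\pi]$ and $P=\pi_2(X)$, and let $\lambda\colon P\times P\to\Lambda$ be the intersection form. All automorphisms, isotopies and cobordisms of $X$ will be oriented and relative to $\partial X$.

When $\pi=1$, Orson and Powell \cite{OP} proved that $\pi_0\Homeo^+(X,\partial X)$ is Saeki's group of Poincar\'e variations \cite{Sae}, multiplied by $H^1(X,\partial X;\Z/2)$ if $X$ is spin. They deduced a similar description of the stable smooth mapping class group. Their proof classifies automorphisms up to pseudo-isotopy, and then uses the theorem of Perron and Quinn that pseudo-isotopy implies topological isotopy \cite{Per,Q86,GGHKP}. This last step fails for general $\pi$ \cite{BG,Cha}. In this article we remove the hypothesis on $\pi$ from the pseudo-isotopy classification and from the stable smooth computation.

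We work with the group $\cH(X)$ of $s$-cobordisms from $X$ to itself, up to isomorphism rel.\ boundary, in the smooth or the topological category. Mapping cylinders embed the group of pseudo-isotopy classes of automorphisms in $\cH(X)$. This embedding is onto in the topological category if $\pi$ is good \cite[Theorem~7.1A]{FQ}, and it is onto in the smooth category, for any $\pi$, after stabilisation \cite{Q83}.

Let $\xi\colon B\to \mathrm{BSCAT}$ be the normal 1-type of $X$ and let $\nu\colon X\to B$ be a normal 1-smoothing. Let $\cH^\xi(X)$ be the group of $s$-cobordisms with a $\xi$-structure that is $\nu$ at both ends. For $\partial X\neq\emptyset$ there is an exact sequence
\begin{equation}\label{eq:rho}
1\to\cH^\xi(X)\to\cH(X)\xrightarrow{\ \rho\ }\Aut_\partial(\xi),
\end{equation}
where $\Aut_\partial(\xi)$ is the group of homotopy classes of self-equivalences of $B$ over $\mathrm{BSCAT}$ and under $\partial X$. The map $\rho$ records the action on the fundamental groupoid and on spin structures; for $\pi=1$ it is the invariant $\Theta$ of \cite{OP}. We say that $X$ has \emph{ribbon boundary} if $\partial X$ is connected, nonempty, and $\pi_1(\partial X)\to\pi$ is onto. In that case $\cH^\xi(X)=\cH(X)$.

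Call $\pi$ \emph{admissible} if it has a finite 2-dimensional $K(\pi,1)$, $\Wh(\pi)=0$, and the assembly map $H_n(B\pi;\bL(\Z))\to L_n(\Lambda)$ is bijective for $n=4,5,6$. The last two conditions follow from the Farrell--Jones conjecture. Examples are finitely generated free groups, fundamental groups of aspherical surfaces, knot groups, and Baumslag--Solitar groups.

In Section~\ref{sec:var} we define a group $\cV(P,\lambda)$ algebraically from the form $(P,\lambda)$. If $P$ is free, it is the group $V(P)$ of Poincar\'e variations over $\Lambda$. In general it is obtained from the variations of a free module mapping onto $P$, by dividing out Eichler transformations along the kernel.

\begin{theoremalpha}\label{thmA}
Let $X$ be a compact, connected, oriented, topological 4-manifold with admissible fundamental group and arbitrary boundary.
\begin{enumerate}
\item If the universal cover $\wt X$ is spin, then $\cH^\xi(X)\cong\cV(P,\lambda)$.
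\item If $\wt X$ is not spin, then $\cH^\xi(X)\cong\cV(P,\lambda)\times H_1(\pi;\Z/2)$.
\end{enumerate}
\end{theoremalpha}

The second factor in (2) is the Kirby--Siebenmann invariant $\ks$. For $\pi=\Z$ and for solvable Baumslag--Solitar groups, which are good, the theorem classifies homeomorphisms up to pseudo-isotopy. The passage to a free module is essential. Example~\ref{ex} gives a homeomorphism of a spin manifold with $\pi=\Z$ that has trivial $\rho$ and trivial equivariant variation, yet is not pseudo-isotopic to the identity.

When $P$ is free the answer looks as it does in \cite{OP}. Call $W\in\cH(X)$ \emph{$\pi$-trivial} if the map $\partial W=\partial(X\times I)\to X\to B\pi$ extends over $W$. These elements form a subgroup $\cH_0(X)$, and each has a variation $\Delta_W$.

\begin{corollaryalpha}\label{corB}
Let $X$ be as above, with $\partial X\ne\emptyset$, with $\pi$ a free group and $P$ a free $\Lambda$-module.
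\begin{enumerate}
\item If $X$ is spin, then $(\Delta,\Theta)\colon\cH_0(X)\to V(P)\times H^1(X,\partial X;\Z/2)$ is an isomorphism.
\item If $X$ is not spin, then $(\Delta,\ks)\colon\cH_0(X)\to V(P)\times H_1(\pi;\Z/2)$ is an isomorphism.
\end{enumerate}
\end{corollaryalpha}

For $\pi=1$, together with the Perron--Quinn theorem, this is \cite[Theorem~A]{OP}.

Our main technical result has no hypothesis on $\pi$. Let $K=\ker(P\to\pi_2(B))$. A \emph{Seifert form} consists of a based free module $A$, a map $\partial\colon A\to K$, and a simple nonsingular sesquilinear form $b$ on $A$ with
\[
b(x,y)+\ol{b(y,x)}=\lambda(\partial x,\partial y).
\]
If $\pi$ has elements of order two, it also carries a quadratic refinement. Witt classes of Seifert forms make up a group $\Sf(X,\xi)$, usually nonabelian (Section~\ref{sec:sf}). If $\pi$ has no element of order two, this group depends only on $(K,\lambda)$. Let $T(W)\in\Omega_5(\xi)$ be the class of $W\cup-(X\times I)$, and write $X_g=X\#^gS^2\times S^2$.

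\begin{theoremalpha}\label{thmC}
For every compact, connected, oriented 4-manifold $X$, smooth or topological, there is an exact sequence of groups
\[
\Omega_6(\xi)\xrightarrow{\ \beta\ }\Sf(X,\xi)\xrightarrow{\ \Phi\ }\cH^\xi(X)\xrightarrow{\ T\ }\Omega_5(\xi).
\]
The image of $\beta$ is central. Every element of $\Omega_5(\xi)$ is the value of $T$ on an automorphism of $X_g$, for some $g$.
\end{theoremalpha}

Now let $X$ be smooth, with $\partial X\neq\emptyset$, and form all connected sums in a collar of one boundary component. The \emph{stable mapping class group} is
\[
\Gamma(X)=\colim_g\pi_0\Diffeo^+(X_g,\partial X).
\]
Let $\Gamma^\xi(X)$ be the kernel of $\rho$ on this group, and let $\wt\Gamma^\xi(X)$ be its analogue for pseudo-isotopy. Put $\Sf_\infty=\colim_g\Sf(X_g,\xi)$, and let $\St(X)$ be the universal central extension of the maximal perfect subgroup of $\Sf_\infty$. Let $MT\theta$ be the Madsen--Tillmann spectrum of the 4-dimensional tangential structure corresponding to $\xi$.

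\begin{theoremalpha}\label{thmD}
Let $X$ be a compact, connected, oriented, smooth 4-manifold with nonempty boundary and any fundamental group.
\begin{enumerate}
\item The image of $\rho\colon\Gamma(X)\to\Aut_\partial(\xi)$ consists of those $\varphi$ for which $(X,\nu)\cup-(X,\varphi\nu)$ vanishes in $\Omega_4(\xi)$.
\item There is an exact sequence $\Omega_6(\xi)\to\Sf_\infty\to\wt\Gamma^\xi(X)\to\Omega_5(\xi)\to0$. The map $\Gamma^\xi(X)\to\wt\Gamma^\xi(X)$ is a central extension, and it is an isomorphism if $\Wh_2(\pi)=0$.
\item There is an exact sequence $\pi_2(MT\theta)\to\St(X)\to\Gamma^\xi(X)\to\pi_1(MT\theta)\to0$.
\end{enumerate}
\end{theoremalpha}

For free groups this becomes explicit. Let $H$ be the hyperbolic plane over $\Lambda$ and put $\cV_\infty=\colim_g\cV((P,\lambda)\oplus H^g)$. A Seifert form determines an element $\partial b^{-1}\partial^*$ of $\cV_\infty$, which we call a \emph{Seifert variation}.

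\begin{corollaryalpha}\label{corE}
Let $X$ be as in Theorem~\ref{thmD}, with $\pi$ free of rank $r$. There is an exact sequence
\[
1\to\cV'\to\Gamma(X)\to\Aut_\partial(\xi)\to1.
\]
If $X$ is not spin, then $\cV'=\cV_\infty$. If $X$ is spin, then $\cV'$ is the subgroup of $\cV_\infty$ generated by the Seifert variations and all squares, and it has index $2^r$.
\end{corollaryalpha}

Here is an outline of the proofs. If $T(W)=0$, then $W\cup-(X\times I)$ bounds a 6-manifold $Z$, which after surgery has homology relative to $X$ only in degree three. Pushing boundaries of cycles apart in the $I$ direction defines a Seifert form on this module. We show that the form determines $W$ and that every form occurs. This proves Theorem~\ref{thmC}. For Theorem~\ref{thmA} we first treat ribbon boundary. We then reduce the general case to this one by removing a 1-complex from $X$, and Theorem~\ref{thmC} computes the effect of putting it back.

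\subsection{Earlier work}
Stong and Wang \cite{SW} classified homeomorphisms of closed manifolds with $\pi=\Z$ up to pseudo-isotopy, and found the extra $\Z/2$ of Theorem~\ref{thmA}(2) in that case. Kreck \cite{Kre01} and Goh \cite{Goh} classified $h$-cobordisms of simply connected 4-manifolds, closed and with boundary respectively; Goh also uses the normal 1-type. For closed manifolds, Hambleton and Kreck \cite{HK} placed $h$-cobordisms in a braid built from the normal 2-type. Existence results for homeomorphisms and $s$-cobordisms with prescribed algebraic data appear in \cite{HKT,CP,CK}, for closed manifolds or $\pi_1$-surjective boundary. These overlap with Proposition~\ref{prop:realise}, whose proof follows the same surgery strategy. Homotopy, topological pseudo-isotopy and smooth pseudo-isotopy are compared in \cite{KK,Gal,OPRW}, and Cha \cite{Cha} detects large subgroups of mapping class groups with the Dax and Freedman--Quinn invariants.

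Our framework is Kreck's modified surgery \cite{Kre99}. Asymmetric forms of fillings come from Quinn's theory of open books \cite{Q79}, and the variation is classically the inverse of the Seifert form \cite{Kau,Lam}. Removing a 1-complex extends a reduction in \cite{OP}, credited there to Teichner. Theorem~\ref{thmD} relies on theorems of Gabai \cite{Gab} and of Galatius and Randal-Williams \cite{GRW}.

\subsection{What is not determined}
We do not compute unstable topological isotopy classes when $\pi\ne1$. In general we determine the images of $\rho$ and $T$ only stably. For a general group we do not evaluate the left-hand maps in the sequences of Theorems~\ref{thmC} and~\ref{thmD}.

\subsection*{Organisation}
Section~\ref{sec:def} contains the definitions, and Section~\ref{sec:main} proves Theorem~\ref{thmC}. Section~\ref{sec:ribbon} treats ribbon boundary, and Section~\ref{sec:A} deduces Theorem~\ref{thmA} and Corollary~\ref{corB}. Section~\ref{sec:stable} proves Theorem~\ref{thmD} and Corollary~\ref{corE}.

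\section{Conventions and definitions of invariants}\label{sec:def}

Modules are right $\Lambda$-modules, and forms are antilinear in the first variable. A star denotes conjugate transposition, so $b^*(x,y)=\ol{b(y,x)}$. In the topological category we use handle theory and surgery in dimensions at least five as provided by \cite[Essay~III]{KS} and \cite[Chapter~9]{FQ}.

\subsection{Normal structures and $s$-cobordisms}
We will prove Theorem~\ref{thmC} for any \emph{reference fibration}. This is a fibration $\xi\colon B\to\mathrm{BSCAT}$ whose fibre has $\pi_i=0$ for $i\geq3$, together with a 2-connected lift $\nu\colon X\to B$ of the stable normal bundle. Note that $\pi_3(B)=0$. For the normal 1-type, $K=\ker(w_2\colon P\to\Z/2)$. For the normal 2-type, $K=0$.

The boundary of a cobordism $W$ from $X$ to $X$ is identified with $\partial(X\times I)$. An element of $\cH^\xi(X)$ is an $s$-cobordism with a $\xi$-structure extending the product structure on the boundary, up to isomorphism and homotopy rel.\ boundary. The product is stacking. Inverses exist by the 6-dimensional $s$-cobordism theorem applied to $W\times I$. Including the right-hand end and retracting to the left-hand end gives a homotopy equivalence $F_W\colon X\to X$ rel.\ boundary, with $F_{WW'}\simeq F_WF_{W'}$. We identify an automorphism with its mapping cylinder.

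The class $T(W)$ is defined for every $\xi$-cobordism from $(X,\nu)$ to itself, and it is additive. In the topological category, let $\ks(W)\in H_1(\pi;\Z/2)$ be the image of the Poincar\'e dual of the Kirby--Siebenmann class of $W\cup-(X\times I)$. It depends only on $T(W)$.

Suppose that $\xi$ is the normal 1-type and $\partial X\ne\emptyset$. The fibre of $\xi$ is aspherical, so the space of $\xi$-structures on $X$ rel.\ boundary has contractible components. It is connected if $X$ has ribbon boundary. By uniqueness of Moore--Postnikov factorisations, $\Aut_\partial(\xi)$ acts freely and transitively on the 2-connected structures. Extend $\nu$ from the left-hand end and the sides of $W$ over all of $W$, and write its restriction to the right-hand end as $\rho(W)\nu$. This defines $\rho$ and proves that \eqref{eq:rho} is exact.

\subsection{Poincar\'e variations}\label{sec:var}
Let $Q$ be a module with a possibly singular Hermitian form $\lambda$. Let $Q\otimes_\Lambda\ol Q$ be generated by biadditive symbols $xy^*$ with $(xa)y^*=x(y\bar a)^*$. It is a ring without unit, with
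\[
(xy^*)(zw^*)=x\lambda(y,z)w^*,\qquad (xy^*)^*=yx^*,
\]
and it acts on $Q$ by $(xy^*)z=x\lambda(y,z)$. For tuples $x,y$ in $Q$ and a matrix $c$, we write $xcy^*=\sum x_ic_{ij}y_j^*$, and $\lambda(x,y)$ for the Gram matrix.

For $Q$ finitely generated and free, the group of \emph{Poincar\'e variations} is
\[
V(Q)=\{d\in Q\otimes_\Lambda\ol Q\mid d+d^*=dd^*=d^*d\},\qquad d\ast d'=d+d'-dd'.
\]
Thus $d\in V(Q)$ means that $1-d$ is unitary. For $\pi=1$ this is the group in \cite[Section~7.1]{OP}.

Let $N\subseteq Q$ lie in the radical of $\lambda$. Given a tuple $n$ in $N$, a tuple $x$ in $Q$, and a matrix $c$ with $c+c^*=\lambda(x,x)$, define the \emph{Eichler variation}
\[
E(n,x,c)=xn^*-nx^*+ncn^*\in V(Q).
\]
These form a normal subgroup $E(N)$. Indeed, the inverse of $E(n,x,c)$ is $E(n,-x,c^*)$, its conjugate by $d$ is $E(n,(1-d)x,c)$, and
\[
E(n,x,c)\ast E(n',x',c')=E\big((n,n'),(x,x'),\bsm c&\lambda(x,x')\\0&c'\esm\big).
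\]

\begin{definition}
For $P$ finitely generated, choose a finitely generated free module $Q$ and a surjection $Q\to P$, with kernel $N$. Pull $\lambda$ back to $Q$, and set $\cV(P,\lambda)=V(Q)/E(N)$.
\end{definition}

\begin{lemma}
Up to canonical isomorphism, $\cV(P,\lambda)$ does not depend on $Q$. In particular it is $V(P)$ when $P$ is free.
\end{lemma}

\begin{proof}
First compare $Q$ with $Q\oplus N_0$, where $N_0$ is free on a tuple $n$ and maps to zero in $P$. The projection $V(Q\oplus N_0)\to V(Q)$ is split, and maps $E(N\oplus N_0)$ onto $E(N)$. An element of its kernel has the form $d=xn^*+ny^*+ncn^*$, with $x,y$ in $Q$. The equation $d+d^*=dd^*=n\lambda(y,y)n^*$ gives $y=-x$ and $c+c^*=\lambda(x,x)$, so $d\in E(N_0)$. Hence the two quotient groups agree. For two choices $Q_1,Q_2$, the sum $Q_1\oplus Q_2\to P$ has this form with respect to either summand.
\end{proof}

\subsection{Seifert forms}\label{sec:sf}
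Let $S\subseteq\{a\in\Lambda\mid a=\bar a\}$ be a subgroup that contains $1$ and all $a+\bar a$, and is closed under $s\mapsto\bar asa$. A \emph{quadratic form} will be a skew-Hermitian form together with a function $\mu$, with values in $\Lambda/S$, satisfying Wall's identities \cite[Theorem~5.2]{Wall}. On a free module it is represented by a sesquilinear form $\psi$, as the pair $\psi-\psi^*$ and $x\mapsto\psi(x,x)$. It is determined by $\psi-\psi^*$ and the values of $\mu$ on a basis.

In Section~\ref{sec:fillings} we associate to $(X,\xi)$ the following data:
\begin{itemize}
\item a subgroup $S$ as above;
\item a free module $\bA$, a surjection $p\colon\bA\to K$, and a form $q$ on $\bA$ with $q+q^*=p^*\lambda p$;
\item a quadratic refinement $\mu_0\colon\ker p\to\Lambda/S$ of the skew-Hermitian form $q|_{\ker p}$.
\end{itemize}

\begin{definition}
A \emph{Seifert form} $s=(A,f,\psi)$ consists of a finitely generated based free module $A$, a map $f\colon A\to\bA$, and a quadratic form $\psi$ on $A$, such that
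\[
b:=f^*qf+\psi-\psi^*
\]
is a simple isomorphism. We put $\partial=pf$, so that $b+b^*=\partial^*\lambda\partial$. Isomorphisms of Seifert forms are required to be simple. The product $ss'$ is $\big(A\oplus A',f+f',\bsm\psi&f^*q^*f'\\0&\psi'\esm\big)$; its form $b$ is $\bsm b&\partial^*\lambda\partial'\\0&b'\esm$.

We call $s$ \emph{elementary} if, after a simple change of basis, it has a basis $l_1,\dots,l_r,m_1,\dots,m_r$ with
\[
\partial l_i=0,\qquad b(l_i,l_j)=0,\qquad b(l_i,m_j)=\delta_{ij},\qquad \psi(l_i,l_i)+\mu_0(fl_i)=0.
\]
Let $\Sf(X,\xi)$ be the quotient of the monoid of isomorphism classes of Seifert forms by the congruence that sets all elementary forms equal to $1$.
\end{definition}

This is a group. Indeed, put $\bar s=(A,f,f^*q^*f-\psi)$, whose form is $b^*$. If $e$ is the basis of $A$, then $s\bar s$ is elementary with respect to $l=(e,-e)$ and $m=(eb^{-1},0)$.

Suppose that $\pi$ has no element of order two. Then $S=\{a\mid a=\bar a\}$, and a quadratic form is the same as a skew-Hermitian form. So $\psi$ is determined by $b$ and $f$, and the last condition for being elementary is automatic. If $s_1,s_2$ differ only in the lift $f$ of $\partial$, then $s_1\bar s_2$ is elementary. Hence $\Sf(X,\xi)$ is the Witt group of the triples $(A,\partial,b)$ of the introduction.

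\begin{lemma}\label{lem:delta}
Suppose that $\pi$ has no element of order two and that $P$ is finitely generated. Given $(A,\partial,b)$, lift the images of the basis of $A$ to a tuple $z$ in $Q$. Then $\delta(A,\partial,b)=[zb^{-1}z^*]$ defines a homomorphism $\delta\colon\Sf(X,\xi)\to\cV(P,\lambda)$.
\end{lemma}

\begin{proof}
The equation $\lambda(z,z)=b+b^*$ shows that $zb^{-1}z^*\in V(Q)$. Inverting the triangular matrix of a product shows that the formula is multiplicative. For an elementary form we have $z=(n,x)$ with $n$ in $N$, and
\begin{equation}\label{eq:elem}
b=\bsm0&1\\-1&c\esm,\qquad b^{-1}=\bsm c&-1\\1&0\esm,\qquad zb^{-1}z^*=E(n,x,c).
\end{equation}
This holds for every choice of lift. Applied to $s\bar s$, it also shows independence of the lift.
\end{proof}

\section{The main pseudo-isotopy classification}\label{sec:main}

In this section $\pi$ is arbitrary and $\xi$ is any reference fibration.

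\subsection{The Seifert form of a filling}\label{sec:fillings}
A \emph{filling} of a $\xi$-cobordism $W$ is a compact $\xi$-manifold $Z^6$ with boundary $(X\times I)\cup W$. We picture $Z$ as a square with bottom $X\times I$, top $W$, and product sides. Gluing fillings of $W$ and $W'$ side by side gives a filling $ZZ'$ of $WW'$.

Suppose that $(Z,X)$ is 2-connected. Put $A=H_3(Z,X\times I;\Lambda)=\pi_3(Z,X)$. The boundary map $\partial\colon A\to P$ has image in $K$. Given $x,y\in A$, choose representative cycles with boundaries in $X\times\{t\}$ and $X\times\{t'\}$ respectively, where $t'<t$. Let $b(x,y)\in\Lambda$ be their intersection number.

For $u\in H_2(X,\partial X;\Lambda)$ let $C(u)$ be the cylinder $u\times I$, oriented so that its ends are $u\times0-u\times1$. It represents a class in $H_3(Z,W;\Lambda)$. We fix the sign of intersection numbers by requiring
\begin{equation}\label{eq:cyl}
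x\cdot C(u)=\lambda(\partial x,u).
\end{equation}
Let $x$ have its boundary at level $1/2$, and $y$ at level $0$. Then $y-C(\partial y)$ has its boundary at level $1$, so its intersection number with $x$ is $-\ol{b(y,x)}$. Hence $b+b^*=\partial^*\lambda\partial$.

Let $S$ consist of all elements of $\Lambda$ that represent self-intersection numbers of immersed 3-spheres in $X\times I\times I$. Intersection numbers vanish in this manifold, so $S$ has the properties required in Section~\ref{sec:sf}. An element of $\ker\partial$ lifts to $\pi_3(Z)$, uniquely up to $\pi_3(X)$. Classes from $\pi_3(X)$ can be pushed off all others, so self-intersection defines a quadratic refinement $\mu_Z\colon\ker\partial\to\Lambda/S$ of $b|_{\ker\partial}$.

Choose countably many generators of $K$. Represent the $j$th by an embedded sphere in $X\times(j,j+1)$, and attach 3-handles along these spheres to the top of $(X\times\R)\times I$. Call the result $Y$, and identify $\R$ with the interior of $I$. The constructions above apply to $Y$, and we define $(\bA,p,q,\mu_0)$ to be its $(A,\partial,b,\mu_Y)$. We fix $Y$ from now on.

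Return to $Z$. Suppose that $A$ is free, and choose a lift $f\colon A\to\bA$ of $\partial$. Glue $Z$ to $-Y$ along $X\times\R$. For $x\in A$, the relative class $(x,-fx)$ has zero boundary, so it is represented by a 3-sphere in $Z\cup-Y$, unique up to $\pi_3(X)$. These spheres have intersection form $b-f^*qf$. Their intersections with $\pi_3(X)$ vanish, since a class of $\pi_3(X)$ can be placed at any level of $X\times\R$. So their self-intersections are well defined in $\Lambda/S$. We obtain a quadratic form $\psi$ on $A$ with $b=f^*qf+\psi-\psi^*$.

Call $Z$ \emph{reduced} if $W$ is an $s$-cobordism, $(Z,X)$ is 2-connected, and $C_*(Z,X;\Lambda)$ is simple chain equivalent to a based free module $A$ in degree three.

\begin{lemma}\label{lem:form}
Let $Z$ be a reduced filling of $W$.
\begin{enumerate}
\item The triple $(A,f,\psi)$ is a Seifert form.
\item We have $\mu_Z(x)=\psi(x,x)+\mu_0(fx)$ for $x\in\ker\partial$. In particular, whether the form is elementary does not depend on $f$.
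\item The form of a product of reduced fillings is the product of their forms.
\item We have $u-(F_W)_*u=\partial b^{-1}\lambda(\partial-,u)$ for all $u\in H_2(X,\partial X;\Lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Consider the exact sequence of chain complexes of the triple $(Z,W,X\times0)$. Under Poincar\'e--Lefschetz duality, which is simple, the map
\begin{equation}\label{eq:dual}
C_*(Z,X\times0)\to C_*(Z,W)\simeq C^{6-*}(Z,X\times I)
\end{equation}
is the adjoint of $b$. Hence $b$ is a simple isomorphism if and only if $C_*(W,X\times0;\Lambda)$ is acyclic with zero torsion.

(2) If $\partial x=0$, then $(x,-fx)$ is the sum of disjoint spheres in $Z$ and in $-Y$.

(3) Let $x\in A$ and $y\in A'$. Cycles in $Z$ and $Z'$ are disjoint, and the boundary of $y$ lies at the higher level. So the form of $ZZ'$ vanishes on $(y,x)$, and therefore equals $\lambda(\partial x,\partial'y)$ on $(x,y)$. The self-intersections of basis elements can be computed in $Z\cup-Y$ and $Z'\cup-Y$. These data determine the quadratic form.

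(4) Let $y\in H_3(Z,X\times0;\Lambda)$ correspond to $C(u)\in H_3(Z,W;\Lambda)$. Then $\partial y=u-(F_W)_*u$, and $b(-,y)=\lambda(\partial-,u)$ by \eqref{eq:cyl}.
\end{proof}

\subsection{Realisation, surgery and bordism}

\begin{lemma}\label{lem:realise}
Every Seifert form is the form of a reduced filling.
\end{lemma}

\begin{proof}
Given $(A,f,\psi)$ with basis $e$, represent the classes $\partial e_i$ by disjoint embedded 2-spheres in the 5-manifold $X\times I$. They are null-homotopic in $B$. So we can attach 3-handles along them to the top of $(X\times I)\times I$ and extend the $\xi$-structure. For the lift $f$, the result has some quadratic form $\psi_0$.

As in the proof of \cite[Theorem~5.8]{Wall}, there is a regular homotopy of the attaching link to another embedded link, whose track has the intersections and self-intersections prescribed by $\psi-\psi_0$. Attach the handles along the new link instead. The sphere representing $(e_i,-fe_i)$ is the union of a disc in $Y$, a component of the track, and the core of a handle. So the new quadratic form is $\psi$.

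The top $W$ is obtained from $X\times I$ by surgeries of codimension three, so $\pi_1(W)=\pi$. By \eqref{eq:dual}, it is an $s$-cobordism.
\end{proof}

\begin{lemma}\label{lem:surgery}
If a reduced filling $Z$ of $W$ has elementary form, then $W=1$ in $\cH^\xi(X)$.
\end{lemma}

\begin{proof}
Represent the $l_i$ by immersed 3-spheres. Their intersection numbers vanish. By Lemma~\ref{lem:form}(2) their self-intersection numbers lie in $S$, so we can make these zero by adding spheres from a collar of $X\times I$. The Whitney trick now makes the spheres disjointly embedded. Their normal bundles are trivial, since $\pi_2(SO(3))=0$.

Do surgery on them to obtain $Z'$. Removing their neighbourhoods cancels the $m_j$ in $C_*(Z,X)$, because $b(l_i,m_j)=\delta_{ij}$, and the new 4-cells cancel the $l_i$. Thus, as in \cite[Lemma~5.7]{Wall}, $X\to Z'$ is a simple homotopy equivalence. The $\xi$-structure extends over each $D^4\times S^2$, since the obstructions have coefficients in $\pi_3$ and $\pi_5$ of the fibre of $\xi$. So $Z'$ is an $s$-cobordism over $B$, rel.\ boundary, from $X\times I$ to $W$. Apply the $s$-cobordism theorem.
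\end{proof}

\begin{lemma}\label{lem:bordism}
Every filling of an $s$-cobordism is $\xi$-bordant rel.\ boundary to a reduced filling. The class of its form in $\Sf(X,\xi)$ depends only on the bordism class.
\end{lemma}

\begin{proof}
Surgeries on 0- and 1-spheres make $Z$ connected with $\pi_1(Z)=\pi$. Then $\pi_2(Z,X)$ is finitely generated. Since $P\to\pi_2(B)$ is onto, generators can be represented by spheres in $Z$ that are null-homotopic in $B$. Surgery on these makes $(Z,X)$ 2-connected, and hence also $(Z,W)$. By duality, $H^k(Z,X;M)=0$ for $k\ge4$ and all modules $M$. So $C_*(Z,X;\Lambda)$ is equivalent to a stably free module in degree three. After connected sums with $S^3\times S^3$, this module is free and has a basis for which the equivalence is simple.

Let $s_1,s_2$ be the forms of one reduced filling for two lifts of $\partial$, and let $Z'$ realise $\bar s_2$. Both $s_1\bar s_2$ and $s_2\bar s_2$ are forms of $ZZ'$, and the latter is elementary. By Lemma~\ref{lem:form}(2) so is the former, whence $[s_1]=[s_2]$.

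Now let $U^7$ be a bordism rel.\ boundary between reduced fillings $Z$ and $Z'$. As above, make $(U,X)$ 2-connected. Then $U$ is 2-connected relative to both ends, so it has a decomposition with only 3- and 4-handles. The middle level is obtained from each of $Z$ and $Z'$ by surgeries on 2-spheres. It remains to see that one such surgery preserves the class of the form.

The sphere is homotopic into $X$, hence isotopic into a collar of the right-hand side of $Z$. So the result is $ZZ_0$, where $Z_0$ is $X\times I\times I$ surgered along a 2-sphere. The filling $Z_0$ is reduced of rank two. It has a basis consisting of the belt sphere $l$ and a class $m$ containing the core of the surgery. As $l$ is embedded and meets $m$ once, the form of $Z_0$ is elementary.
\end{proof}

\subsection{Stabilisation and the proof of Theorem~\ref{thmC}}
Let $U_g$ be $X\times I$ with $g$ trivial 2-handles attached. It is a cobordism from $X$ to $X_g$. Extend $\nu$ over it so that the new 2-spheres are null-homotopic in $B$, and let $\nu_g$ be the restriction to $X_g$. Then $\ker(\pi_2(X_g)\to\pi_2(B))=K\oplus H^g$. The next lemma is the argument behind Kreck's stable classification \cite{Kre99}.

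\begin{lemma}\label{lem:stable}
Let $W$ be a $\xi$-cobordism from $(X,\nu)$ to $(X,\nu')$, where $\nu'$ is also 2-connected. Then $W$ is $\xi$-bordant rel.\ boundary to $U_g\cup_F-U_g$, for some $g$ and some automorphism $F$ of $X_g$ that identifies $\nu_g$ with $\nu'_g$ up to homotopy. If $W\to B$ is 2-connected, then $W$ itself has this form. If $\nu=\nu'$, then $T(F)=T(W)$.
\end{lemma}

\begin{proof}
By surgery, make $W\to B$ 2-connected. Then $W$ has a decomposition with only 2- and 3-handles. Each 2-handle is attached along a null-homotopic circle. As $P\to\pi_2(B)$ is onto, we can choose a null-homotopy whose union with the core is trivial in $\pi_2(B)$. This sphere has $w_2=0$, so the framing is untwisted. Homotopy implies isotopy for circles in $X$, so the 2-handles form a copy of $U_g$ with its standard structure. The same holds from the other end, with the same $g$ by the Euler characteristic. The middle level gives $F$. The last claim holds because the double of $U_g$ is bordant to a product.
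\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Given a Seifert form $s$, realise it by a reduced filling of some $W$, and put $\Phi(s)=W$. Suppose that $W_1$ and $W_2$ both arise from $s$, and that $W'$ arises from $\bar s$. Lemmas~\ref{lem:form}(3) and~\ref{lem:surgery} give $W_1W'=1=W_2W'$. So $\Phi(s)$ is well defined. By the same lemmas, $\Phi$ is multiplicative and kills elementary forms.

For a closed $\xi$-manifold $M^6$, let $\beta(M)$ be the class assigned by Lemma~\ref{lem:bordism} to the filling $(X\times I\times I)\sqcup M$. Multiplying a filling $Z$ by this one, on either side, gives $Z\sqcup M$. So $\beta$ is a homomorphism with central image.

We have $T(W)=0$ if and only if $W$ has a filling. By Lemma~\ref{lem:bordism}, this is equivalent to $W\in\operatorname{im}\Phi$. Clearly $\Phi\beta=1$. If $\Phi(s)=1$, then $s$ is the form of a filling $Z$ of $X\times I$. This filling is bordant rel.\ boundary to $(X\times I\times I)\sqcup M$, where $M=Z\cup-(X\times I\times I)$. So $[s]=\beta(M)$.

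For the final claim, apply Lemma~\ref{lem:stable} to the disjoint union of $X\times I$ and a closed 5-dimensional $\xi$-manifold.
\end{proof}

\section{Manifolds with ribbon boundary}\label{sec:ribbon}

In this section $X$ is topological, $\partial X\ne\emptyset$, $\pi$ is admissible, and $P$ is finitely generated and free. From Section~\ref{sec:realise} on, $X$ also has ribbon boundary. We will prove the following special case of Theorem~\ref{thmA}.

\begin{theorem}\label{thm:ribbon}
Suppose that $X$ has ribbon boundary. If $\wt X$ is spin, then $\Delta\colon\cH(X)\to V(P)$ is an isomorphism. Otherwise $(\Delta,\ks)\colon\cH(X)\to V(P)\times H_1(\pi;\Z/2)$ is an isomorphism.
\end{theorem}

\subsection{The variation of an $s$-cobordism}
Let $c\colon X\to\mathbf P$ be the Postnikov 2-type. Homotopy classes of maps $X\to\mathbf P$ over $B\pi$ that agree with $c$ on $\partial X$ are classified by their difference from $c$. This difference lies in $H^2(X,\partial X;P)$, which is $P\otimes_\Lambda\ol P$ by duality and freeness. Write $c_d$ for the map with difference $d$. For $W\in\cH_0(X)$, define $\Delta_W$ by $cF_W\simeq c_{\Delta_W}$. We choose the sign so that, if $\Delta_W=\sum x_iy_i^*$, then
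\begin{equation}\label{eq:var}
u-(F_W)_*u=\sum x_i\lambda(y_i,u)\qquad\text{for }u\in H_2(X,\partial X;\Lambda).
\end{equation}
The map $H_2(X,\partial X;\Lambda)\cong H^2(X;\Lambda)\to P^*$ is onto, since $H^3(\pi;\Lambda)=0$. So \eqref{eq:var} determines $\Delta_W\in\Hom(P^*,P)$. It follows that $\Delta_{WW'}=\Delta_W\ast\Delta_{W'}$, and Lemma~\ref{lem:form}(4) gives
\begin{equation}\label{eq:PL}
\Delta_{\Phi(s)}=\delta(s).
\end{equation}
If we extend an $s$-cobordism of a codimension zero submanifold by a product, the difference class is pushed forward by the inclusion.

Write $D(P)=H_4(K(P,2))$ for the symmetric tensors in $P\otimes_\Z P$. As $\pi$ is torsion-free, it acts freely on unordered pairs from the standard $\Z$-basis of $P$. Hence $D(P)$ and $(P\otimes_\Z P)/D(P)$ are free $\Lambda$-modules.

\begin{lemma}\label{lem:poincare}
The map $c_d$ lifts to a map $X\to X$, rel.\ boundary, if and only if $d+d^*=d^*d$. In particular $\Delta_W\in V(P)$.
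\end{lemma}

\begin{proof}
Let $z\in H_4(\mathbf P)$ be the class of the double $X\cup-X$, mapped by $c$ and $c_d$. The pair $(\mathbf P,X)$ is 3-connected. So the only obstruction to a lift lies in
\[
H^4(X,\partial X;\pi_4(\mathbf P,X))\cong H_4(\mathbf P,X),
\]
and up to sign it is the image of $z$. Since $H_4(X)=0$, it vanishes exactly when $z=0$.

The Serre spectral sequence gives $H_4(\mathbf P)=D(P)\otimes_\Lambda\Z$, and this injects into $P\otimes_\Lambda\ol P$. Thus $z$ is detected by cup products of classes in $H^2(\mathbf P;\Lambda)$. Suppose such a class restricts on $X$ to the dual of $u$. Its pullback to the double is the pullback along the fold map, minus the class dual to $du\in P$, supported in one half. The fold map has degree zero. So, up to an overall sign, the product of two such classes evaluates to
\[
\lambda(du,u')+\lambda(u,du')-\lambda(du,du').
\]
These numbers all vanish exactly when $d+d^*=d^*d$.

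Finally, $1-\Delta_W$ is invertible because $W$ is. So its left inverse $1-\Delta_W^*$ is two-sided.
\end{proof}

\begin{lemma}\label{lem:destab}
Let $W\in\cH_0(X_g)$ have $\Delta_W=0$. Then there is $W'\in\cH_0(X)$ with $\Delta_{W'}=0$, with $\ks(W')=\ks(W)$, and with $\rho(W')=\rho(W)$.
\end{lemma}

\begin{proof}
Let $U'_g$ be the cobordism from $X_g$ to $X$ consisting of the 3-handles that cancel $U_g$. Put $W'=U_g\cup W\cup U'_g$. Since $F_W$ is the identity on $\pi_2$, the 3-handles cancel the 2-handles algebraically, so $W'$ is an $s$-cobordism. A relative 2-cycle in $X$ can be chosen to miss the handles, so $\Delta_{W'}=0$ by \eqref{eq:var}. Normal 1-smoothings of $X$ and of $X_g$ correspond across $U_g$ and $U'_g$, which gives the claim about $\rho$. The claim about $\ks$ follows from additivity.
\end{proof}

\subsection{Realising the invariants}\label{sec:realise}
Let $E_8$ denote Freedman's closed spin 4-manifold of signature $8$. For a loop $\gamma$ in $X$, let $N_\gamma$ be the sum of $X\times I$ and $S^1\times E_8$ along the circles $\gamma\times\{1/2\}$ and $S^1\times\{\mathrm{pt}\}$. There is a degree one normal map $N_\gamma\to X\times I$ that is the identity on the boundary. Its surgery obstruction is the image of $[\gamma]$ under the assembly isomorphism $H_1(\pi;\Z)\cong L_5(\Lambda)$.

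\begin{proposition}\label{prop:realise}
The map $\Delta\colon\cH(X)\to V(P)$ is onto. If $\wt X$ is not spin, then so is $\ks\colon\ker\Delta\to H_1(\pi;\Z/2)$.
\end{proposition}

\begin{proof}
Given $d\in V(P)$, Lemma~\ref{lem:poincare} gives a map $F\colon X\to X$ rel.\ boundary with variation $d$. It induces isomorphisms on $\pi_1$ and $\pi_2$. Ribbon boundary implies $H_k(\wt X)=0$ for $k\geq3$, so $F$ is a homotopy equivalence.

Its normal invariant lies in $\Z\oplus H_2(X;\Z/2)$. The surgery obstruction is zero, and it factors through the injective assembly map on $\Z\oplus H_2(\pi;\Z/2)$. So the normal invariant is $(0,n)$, where $n$ is the reduction of some $x\in P$.

We use two standard formulae; see \cite{KT} and \cite[Theorem~5.1]{CH}. First, a normal invariant $(0,n)$ changes the Kirby--Siebenmann invariant by $w_2(n)$. Here source and target are both $X$, so $w_2(x)=0$. Second, the pinch map $\tau\colon X\to X\vee S^4\to X$ along $x\circ\eta^2$ has normal invariant $(0,(1+w_2(x))n)$. It acts trivially on cohomology and on $\mathbf P$. Hence $\tau F$ has variation $d$ and trivial normal invariant.

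Choose a normal bordism from the identity to $\tau F$, and cancel its obstruction in $L_5(\Lambda)$ by stacking with some $N_\gamma$. Surgery gives an $s$-cobordism $W$ with $F_W\simeq\tau F$.

For the second claim, let $M=(S^1\times D^3)\#\CP^2\#\ol{\CP}{}^2$. Let $F_1$ be the homeomorphism that pushes the summand $\CP^2$ once around $S^1$. By Freedman's classification \cite[Chapter~10]{FQ}, $\CP^2\#\ol{\CP}{}^2$ is homeomorphic to $*\CP^2\#{*\ol{\CP}{}^2}$ by a map matching the standard homology bases. Use this second decomposition to define $F_2$, which pushes $*\CP^2$ once around $S^1$.

The maps $F_1$ and $F_2$ induce the same isometry of the nonsingular form on $\pi_2(M)$, so $F_1F_2^{-1}$ has zero variation. The mapping torus of $F_1$ is a sum, along a circle, of a product mapping torus with $S^1\times\CP^2$, and likewise for $F_2$ and $S^1\times{*\CP^2}$. Hence $\ks(F_1)=0$ and $\ks(F_2)\neq0$.

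Since $\wt X$ is not spin, $X\#\CP^2\#\ol{\CP}{}^2\cong X_1$. Embed $M$ in this manifold along any loop $\gamma$, extend $F_1F_2^{-1}$ by the identity, and apply Lemma~\ref{lem:destab}. The result has $\Delta=0$ and $\ks=[\gamma]$.
\end{proof}

\subsection{Bordism over the normal 2-type}
Let $\xi_2\colon B_2\to\mathrm{BSTop}$ be the normal 2-type. Thus $B_2$ is the homotopy pullback of $\mathbf P\to K(\Z/2,2)\leftarrow\mathrm{BSTop}$, where both maps represent $w_2$.

\begin{lemma}\label{lem:omega}
The group $\Omega_5(\xi_2)$ is $H_1(\pi;\Z)$ if $\wt X$ is spin, and $H_1(\pi;\Z)\oplus H_1(\pi;\Z/2)$ otherwise. The element $[\gamma]\in H_1(\pi;\Z)$ is $T(N_\gamma)$.
\end{lemma}

\begin{proof}
Let $\wt\Omega_q$ be the bordism groups of the universal cover of $B_2$. There is a spectral sequence $H_p(\pi;\wt\Omega_q)\Rightarrow\Omega_{p+q}(\xi_2)$, concentrated in $p\le2$. The universal cover is a colimit of normal 2-types of simply connected 4-manifolds. By \cite[Proposition~5.1]{OP}, $\Omega_5$ vanishes for each of those, so $\wt\Omega_5=0$.

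In lower degrees we use the James spectral sequence $H_p(K(P,2);\Omega_q^{\mathrm{TopSpin}})\Rightarrow\wt\Omega_{p+q}$. For $p\le4$, its differentials $d_2$ out of the rows $q=0,1$ are dual to $x\mapsto\mathrm{Sq}^2x+wx$, where $w=w_2|_P$ \cite[Section~5]{OP}. On $H^2$ this map is $x\mapsto x(x+w)$, with kernel $\{0,w\}$. It follows that $\wt\Omega_3=0$, and that there is an exact sequence
\[
0\to\Omega'\to\wt\Omega_4\to D'\to0,\qquad D'=\ker\big(d_2\colon D(P)\to P/2P\big).
\]
Here $\Omega'$ contains $\Z\cdot[E_8]$ with index one if $w=0$, and with index at most two otherwise.

If $w\neq0$, map $\CP^2$ and $*\CP^2$ to $K(P,2)$ by the same class $x$ with $w(x)=1$. Their difference lies in $\Omega'$, has signature zero, and has nonzero Kirby--Siebenmann invariant. So in this case $\Omega'\cong\Z\oplus\Z/2$. In both cases $\Omega'$ is detected by characteristic numbers, so $\pi$ acts trivially on it.

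Let $J=D(P)/D'\subseteq P/2P$. As $\pi$ has dimension at most two, $H_2(\pi;-)$ preserves injections. Since $D(P)$ and $P$ are free, we get $H_2(\pi;D')=0$ and
\[
H_1(\pi;D')\cong H_2(\pi;J)\subseteq H_2(\pi;P/2P)=0.
\]
Therefore $\Omega_5(\xi_2)\cong H_1(\pi;\wt\Omega_4)\cong H_1(\pi;\Omega')$. The class $[\gamma]\otimes[E_8]$ is represented by $S^1\times E_8$, and hence equals $T(N_\gamma)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ribbon}}
Put $\cT=\ker(\Delta\colon\cH(X)\to V(P))$. The fibre of $B_2\to B$ is an Eilenberg--Mac Lane space with $\pi_2=K$. The obstruction to lifting the $\xi$-structure of $W$ to $B_2$, rel.\ boundary, lies in $H^3(W,\partial W;K)\cong H^2(X,\partial X;K)$. Its image in $H^2(X,\partial X;P)$ is $\pm\Delta_W$.

As $H^1(X,\partial X;-)$ vanishes for all coefficients, this change of coefficients is injective, and a lift is unique if it exists. So each $W\in\cT$ has a unique $\xi_2$-structure. We obtain a homomorphism $T_2\colon\cT\to\Omega_5(\xi_2)$.

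\begin{lemma}\label{lem:inj}
The map $T_2$ is injective.
\end{lemma}

\begin{proof}
Suppose $T_2(W)=0$. By Theorem~\ref{thmC} for $\xi_2$, we have $W=\Phi(A,0,b)$ with $b$ nonsingular and skew-Hermitian. Choose a quadratic refinement of $b$ in Wall's sense, giving an element of $L_6(\Lambda)$.

The normal invariants of $X\times I\times I$ rel.\ boundary map onto $H_6(B\pi;\bL(\Z))=\Z/2\oplus H_2(\pi;\Z)$, and hence onto $L_6(\Lambda)$. So there is a 3-connected degree one normal map $Z\to X\times I\times I$, a homeomorphism on the boundary, whose kernel form is stably isomorphic to $b$. The map $G/\mathrm{Top}\to\mathrm{BSTop}$ lifts to $\mathrm{BTopSpin}$, so $Z$ has a $\xi_2$-structure that is the product structure on the boundary. Thus $Z$ is a reduced filling of $X\times I$. Hyperbolic forms are elementary, so its class is $[A,0,b]$. Hence $W=1$.
\end{proof}

\begin{lemma}\label{lem:L5}
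If $W\in\cT$ and $T_2(W)=T(N_\gamma)$, then $[\gamma]=0$ in $H_1(\pi;\Z)$.
\end{lemma}

\begin{proof}
Make $N_\gamma\to X\times I$ 2-connected by surgery. By Lemma~\ref{lem:stable} for $\xi_2$, it then has the form $U_g\cup_F-U_g$, with $T(F)=T_2(W)$. The surgery kernel of the middle level is $H^g$, and $F$ restricts to an isometry $\alpha$ of it. The two halves are the traces of surgeries on two lagrangians related by $\alpha$. So the surgery obstruction of $N_\gamma$ is $\pm[\alpha]\in L_5(\Lambda)$; see \cite[Chapter~6]{Wall} and \cite[Chapter~12]{Ran}. It suffices to show that $[\alpha]=0$.

Apply Theorem~\ref{thmC} to $X_g$, with reference fibration $\xi_2$ and so with kernel $H^g$. It shows that $F$ is the product of some $\Phi(A,\partial,b)$, where $\partial\colon A\to H^g$, with the stabilisation of $W$. The latter acts trivially on $\pi_2$. By Lemma~\ref{lem:form}(4),
\[
\alpha=1-\partial b^{-1}\partial^*\lambda.
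\]

Give $H^g\oplus A\oplus A^*$ the hyperbolic form $\langle-,-\rangle$, and define maps from $A$ to it by $j_0a=(\partial a,a,0)$ and $j_1a=(0,a,ba)$. Both pull the form back to $b+b^*$. So $\alpha_iv=v-j_ib^{-1}\langle j_i-,v\rangle$ is an isometry for $i=0,1$. The map
\[
(z,a,\phi)\mapsto(z-\partial a,\ a,\ \phi+\partial^*\lambda z-b^*a)
\]
is an isometry carrying $j_0$ to $j_1$, so $\alpha_0$ and $\alpha_1$ are conjugate. Now $\alpha_0$ fixes the isotropic summand $A$ pointwise and induces $\alpha$ on $A^\perp/A$, so $[\alpha_0]=[\alpha]$. On the other hand $\alpha_1$ fixes $H^g$, and sends $A^*$ to the complementary lagrangian $A$. So $[\alpha_1]=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ribbon}]
By Lemmas~\ref{lem:inj} and~\ref{lem:L5}, $\cT$ injects into $\Omega_5(\xi_2)/H_1(\pi;\Z)$. If $\wt X$ is spin, this quotient is zero by Lemma~\ref{lem:omega}. Otherwise it is the finite group $H_1(\pi;\Z/2)$. In that case $\ks\colon\cT\to H_1(\pi;\Z/2)$ is onto by Proposition~\ref{prop:realise}, and so it is bijective. The same proposition shows that $\Delta$ is onto.
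\end{proof}

\section{The proofs of Theorem~\ref{thmA} and Corollary~\ref{corB}}\label{sec:A}

Let $X$ be topological, with $\pi$ admissible and arbitrary boundary. Let $C\subseteq X$ be the union of a boundary collar (or a 0-handle, if $X$ is closed) and some 1-handles, chosen so that $C$ is connected and $\pi_1(C)\to\pi$ is onto. Let $X'$ be the closure of $X\setminus C$. By general position $X'\to X$ is 2-connected, and $X'$ has ribbon boundary. In particular $X'$ has the same normal 1-type as $X$.

By duality, $H^k(X';M)=0$ for $k\ge3$ and all $M$. So the 2-connected pair $(B\pi,X')$ has no cohomology above degree three. It follows that $Q:=\pi_2(X')=H_3(B\pi,X';\Lambda)$ is finitely generated and stably free. Adding a trivial 1-handle to $C$ adds a summand $\Lambda$ to $Q$, so we may assume that $Q$ is free. Let $N$ be the kernel of the surjection $Q\to P$. Then $\cV(P,\lambda)=V(Q)/E(N)$.

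\begin{lemma}\label{lem:onto}
Extension by $C\times I$ defines a surjection $\iota\colon\cH(X')\to\cH^\xi(X)$.
\end{lemma}

\begin{proof}
Given $W\in\cH^\xi(X)$, we embed $C\times I$ in $W$, compatibly with the boundary and with the $\xi$-structures. We proceed one handle at a time. A $k$-handle of $C$, with $k\le1$, gives a thickened $(k+1)$-disc to be embedded, with prescribed framed boundary, in the complement $W_1$ of the previous ones.

The map $W_1\to B$ is 2-connected by general position. So the core, with its map to $B$, can be compressed into $W_1$ rel.\ boundary. As $2(k+1)<5$, we may take it to be embedded. The compression gives a stable normal framing extending the given one. This framing destabilises, because $\pi_k(SO(4-k))\to\pi_k(SO)$ is an isomorphism.

The final complement has fundamental group $\pi$. By a Mayer--Vietoris argument with $\Lambda$ coefficients it is an $h$-cobordism of $X'$. It is an $s$-cobordism, since $\Wh(\pi)=0$.
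\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Extension by products maps the sequence of Theorem~\ref{thmC} for $X'$ to that for $X$. It is the identity on the bordism groups, and on Seifert forms it composes $\partial$ with $Q\to P$. By Theorem~\ref{thm:ribbon} and Lemma~\ref{lem:onto}, it suffices to prove that
\[
\ker\iota=\{W\in\cH(X')\mid T(W)=0,\ \Delta_W\in E(N)\},
\]
and that $\Delta$ maps this group onto $E(N)$. For then $\ker\iota$ corresponds to $E(N)$ if $\wt X$ is spin, and to $E(N)\times0$ otherwise.

Suppose $\iota(W)=1$. Then $T(W)=0$, so $W=\Phi(s')$ for some $s'\in\Sf(X',\xi)$. The image $s\in\Sf(X,\xi)$ of $s'$ has $\Phi(s)=1$, so $s=\beta(M)$ for some $M$. Replacing $s'$ by $s'\beta(M)^{-1}$, we may assume that $s=1$. Then $\delta(s)$ is trivial in $V(Q)/E(N)$. By \eqref{eq:PL}, this says that $\Delta_W\in E(N)$.

Conversely, take $E(n,x,c)\in E(N)$. The equation $\lambda(x_i,x_i)=c_{ii}+\bar c_{ii}$ gives $w_2(x_i)=0$. So the tuple $(n,x)$ and the matrix $\bsm0&1\\-1&c\esm$ define a Seifert form $s'$ for $X'$. It becomes elementary for $X$, so $\Phi(s')\in\ker\iota$. By \eqref{eq:elem} and \eqref{eq:PL}, $\Phi(s')$ has variation $E(n,x,c)$. By Theorem~\ref{thm:ribbon}, it is the only element with this variation and with $T=0$. This proves both claims.
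\end{proof}

The construction shows that the isomorphism of Theorem~\ref{thmA} sends $\Phi(s)$ to $\delta(s)$, with $\ks=0$, and that it commutes with stabilisation. If $P$ is free and $\partial X\neq\emptyset$, its first component is $\Delta$, by naturality of variations.

\begin{proof}[Proof of Corollary~\ref{corB}]
As $\pi$ is free, $X$ is spin if and only if $\wt X$ is. If $X$ is not spin, then $B=B\pi\times\mathrm{BSTop}$. So $\cH_0(X)=\cH^\xi(X)$, and Theorem~\ref{thmA} applies.

If $X$ is spin, then $B=B\pi\times\mathrm{BTopSpin}$. The restriction of $\rho$ to $\cH_0(X)$ is the difference of spin structures $\Theta$, with values in $H^1(X,\partial X;\Z/2)$ and with kernel $\cH^\xi(X)$. By Theorem~\ref{thmA}, it remains to show that $\Theta$ is onto.

Change the spin structure of $\nu$ by a given class $x$, to obtain $\nu'$. The group $\Omega_4(\xi)\cong\Z$ is detected by the signature, so $(X,\nu)$ and $(X,\nu')$ are $\xi$-cobordant. Lemma~\ref{lem:stable} gives $F\in\cH_0(X_g)$ with $\Theta(F)=x$. By Lemma~\ref{lem:poincare} and Theorem~\ref{thmA}, we can multiply $F$ by an element of $\cH^\xi(X_g)$ to make its variation zero. Now apply Lemma~\ref{lem:destab}.
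\end{proof}

\begin{example}\label{ex}
Let $X\subseteq S^1\times D^3$ be the exterior of a circle that winds twice around $S^1$. Then $X$ is spin, $\Lambda=\Z[t^{\pm1}]$, $P=\Lambda/(t^2-1)$ and $\lambda=0$. Take $Q=\Lambda$. The group $V(Q)$ is free abelian on the elements $v_k=t^k-t^{-k}$ with $k\geq1$. The subgroup $E(N)=\{m-\bar m\mid m\in N\}$ is spanned by the $v_{k+2}-v_k$, for $k\in\Z$. As $v_0=0$ and $v_{-1}=-v_1$, we find that $\cV(P,\lambda)\cong\Z/2$, generated by $v_1$.

This generator maps to zero in $P\otimes_\Lambda\ol P=\Lambda/(t^2-1)$. Since $\Z$ is good, Theorem~\ref{thmA} gives a homeomorphism $F$ with $\rho(F)=1$ and $u-F_*u=0$ for all $u\in H_2(X,\partial X;\Lambda)$, which is not pseudo-isotopic to the identity.
\end{example}

\section{The stable smooth mapping class group}\label{sec:stable}

Now let $X$ be smooth with $\partial X\ne\emptyset$. Regard $X_g$ as the complement of a collar in $X_{g+1}$. We choose the manifolds $Y$ of Section~\ref{sec:fillings} to be nested, by adding two handles at each stage. This gives the maps that define $\Sf_\infty$, and they are compatible with Theorem~\ref{thmC}.

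Let $\Sigma$ be the primary Hatcher--Wagoner invariant \cite{HW}, a natural homomorphism from pseudo-isotopies to $\Wh_2(\pi)$. We use the following three results.
\begin{enumerate}
\item[(a)] A smooth $s$-cobordism of 4-manifolds, rel.\ boundary, becomes a product after finitely many sums along an arc with $(S^2\times S^2)\times I$ \cite{Q83}.
\item[(b)] Suppose that $f$ is pseudo-isotopic to the identity by a pseudo-isotopy with $\Sigma=0$. Then $f$ is isotopic to some $f'$ that is the identity on finitely many balls, and that becomes isotopic to the identity when copies of $S^2\times S^2$ are added in those balls \cite[Theorem~2.5]{Gab}.
\item[(c)] Consider the moduli space of 4-manifolds with 2-connected $\theta$-structure and fixed nonempty boundary. If it is nonempty, its homotopy colimit under stabilisation has an acyclic map to $\Omega^\infty MT\theta$ \cite[Theorem~1.5]{GRW}.
\end{enumerate}

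\begin{lemma}\label{lem:gabai}
A diffeomorphism $f$ as in \textup{(b)} is trivial in $\Gamma(X)$.
\end{lemma}

\begin{proof}
After an isotopy, the balls lie in a collar on which $f$ is the identity. Relative to the balls, $f'$ differs from $f$ by pushing the framed balls around loops $\gamma_i\in\pi$. After stabilising, such a push multiplies the $i$th hyperbolic summand of $\pi_2$ by $\gamma_i$. The stabilisations of both $f$ and $f'$ fix these summands, so every $\gamma_i$ is trivial. Thus $f$ and $f'$ differ by Dehn twists about the boundaries of the balls. These twists are trivial after stabilising, as one sees by rotating one factor of $S^2\times S^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD}]
(1) If $\varphi=\rho(F)$, then $U_g\cup_F-U_g$ is a $\xi$-cobordism from $(X,\nu)$ to $(X,\varphi\nu)$. The converse is Lemma~\ref{lem:stable}.

(2) By (a), $\wt\Gamma^\xi(X)=\colim_g\cH^\xi(X_g)$. So the exact sequence is the colimit of Theorem~\ref{thmC}. If $\Wh_2(\pi)=0$, then $\Gamma^\xi(X)\to\wt\Gamma^\xi(X)$ is injective by Lemma~\ref{lem:gabai}.

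In general, let $\Psi$ be a pseudo-isotopy from the identity to $f$, and let $h$ represent an element of $\Gamma^\xi(X)$ on the same $X_g$. The commutator of $h\times\mathrm{Id}$ and $\Psi$ is a pseudo-isotopy from the identity to $[h,f]$. Its invariant is $h_*\Sigma(\Psi)-\Sigma(\Psi)$, which is zero because $h$ acts trivially on $\pi$. By Lemma~\ref{lem:gabai}, $[h,f]$ is stably trivial. So the kernel is central.

(3) The space of $\theta$-structures on $X_g$ rel.\ boundary has contractible components. So the component of the colimit in (c) that contains $X$ has fundamental group $\Gamma^\xi(X)$. Let $G$ be the fundamental group of the homotopy fibre. There is an exact sequence
\[
\pi_2(MT\theta)\to G\to\Gamma^\xi(X)\to\pi_1(MT\theta)\to0,
\]
in which the first map has central image. The fibre is acyclic, so $H_1(G)=H_2(G)=0$. Hence the commutator subgroup $D$ of $\Gamma^\xi(X)$ is perfect, and $G$ is its universal central extension. By (2), $D$ is a central extension of the commutator subgroup $\wt D$ of $\wt\Gamma^\xi(X)$. So $G$ is also the universal central extension of $\wt D$.

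As $\Omega_5(\xi)$ is abelian, $\wt D$ lies in the image of $\Phi$. Its preimage $R\subseteq\Sf_\infty$ is a central extension of $\wt D$, by Theorem~\ref{thmC}. Thus $[R,R]$ is a perfect central extension of $\wt D$, and has the same universal central extension. Every perfect subgroup of $\Sf_\infty$ maps into $\wt D$, so it lies in $R$ and hence in $[R,R]$. Therefore $[R,R]$ is the maximal perfect subgroup, and $G\cong\St(X)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corE}]
For $\pi$ free, $\Omega_4(\xi)$ is detected by the signature. So $\rho$ is onto, by Theorem~\ref{thmD}(1).

Consider the map from $\Gamma^\xi(X)$ to the colimit of the topological groups $\cH^\xi(X_g)$. For free fundamental groups, topologically pseudo-isotopic diffeomorphisms are smoothly pseudo-isotopic \cite[Theorem~D]{OPRW}, and $\Wh_2(\pi)=0$ \cite{HW}. So this map is injective, by Lemma~\ref{lem:gabai}. A topological $s$-cobordism $W$ of $X_g$ is smoothable rel.\ boundary exactly when $\ks(W)=0$ \cite[Essay~IV]{KS}. By (a), the image is therefore the kernel of $\ks$.

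If $X$ is not spin, this kernel is $\cV_\infty$ by Theorem~\ref{thmA}. If $X$ is spin, then Theorems~\ref{thmA} and~\ref{thmC} give a surjection
\[
T\colon\cV_\infty\to\Omega_5^{\mathrm{TopSpin}}(B\pi)\cong\Z^r,
\]
whose kernel consists of the Seifert variations. The target has a basis of manifolds $S^1\times E_8$, and $E_8$ has nonzero Kirby--Siebenmann invariant. So $\ks$ is the reduction of $T$ modulo two. Its kernel is generated by the Seifert variations and the squares, and has index $2^r$.
\end{proof}

\end{document}
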